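# Lefschetz theorems with bounded wild ramification

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a normal projective variety over an algebraically closed field of characteristic $p>0$, and let $D$ be an effective Cartier divisor. We prove that a smooth complete intersection of hypersurfaces from a linear system more ample than $D$ satisfies the Lefschetz theorem, for monodromy and for cohomology, simultaneously for all local systems with ramification bounded by $D$. This answers a question of Deligne, with no bound on the rank and no transversality assumption. We then prove the non-abelian analogue of the Kerz–Saito isomorphism theorem. It holds exactly in every bounded rank. For the whole fundamental group with modulus, it holds up to a relative error $O(1/\text{degree})$ in the modulus, and we show that an error of this size is unavoidable.

## 1. Introduction

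Throughout, $k$ is algebraically closed of characteristic $p>0$, $\ell\ne p$ is a prime, and *cover* means finite étale cover. Base points are omitted.

### 1.1. Two problems

Because of wild ramification, the Lefschetz theorem fails for the fundamental group of an open variety, already for $\mathbb A^2$. Two problems ask whether bounding the ramification restores it.

**Deligne's question** ([ES, §1]; see also [HT, Question 1.3]). Let $U_0$ be a smooth variety with a normal compactification $X_0$, and let $D_0$ be an effective Cartier divisor supported on the boundary. Consider the lisse $\overline{\mathbb Q}_\ell$-sheaves of rank $\le r$ whose Swan conductors on all curves are bounded by $D_0$. Is there one curve in $U_0$ on which they all keep their monodromy groups?

**The non-abelian Kerz–Saito problem.** Kerz and Saito proved a Lefschetz isomorphism theorem for the abelian fundamental group with modulus, and expected a non-commutative analogue [KS, §1]. Esnault and Kindler raise the same problem [EKi, §7].

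The best previous results that I know of are the following.

* For tame covers, surjectivity is due to Drinfeld [Dr, Appendix C]. The isomorphism theorem, for a normal crossings compactification, is due to Esnault and Kindler [EKi].
* In rank one, Kerz and Saito [KS] treat normal crossings compactifications. Esnault and Srinivas [ES] answer Deligne's question in rank one for normal compactifications.
* In higher rank, Hu and Teyssier [HT, Theorem 1.4] fix a finite coefficient ring and bounds on rank and ramification. They find finitely many hyperplanes such that each sheaf keeps its monodromy on one of them. That hyperplane depends on the sheaf.

### 1.2. Results

Let $X$ be a normal irreducible projective variety of dimension $n$, let $D$ be an effective Cartier divisor, and put $U=X_{\rm sm}\setminus D$.

An *arc* is a $k$-morphism $\phi:\operatorname{Spec}k[[t]]\to X_{\rm sm}$ sending the generic point into $U$ and the closed point into $D$. Put $K=k((t))$, and let $G_K^a$ be the ramification groups in the upper numbering. For a cover or a lisse sheaf $V$ on $U$, put
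$$c_\phi(V)=1+\inf\{a>0: G_K^a\text{ acts trivially on }\phi^*V\}.$$
This is one plus the largest slope. For a ramified character it is the Artin conductor.

For a rational number $\gamma\ge1$, we say that $V$ is **bounded by $\gamma D$** if
$$c_\phi(V)\le\gamma\operatorname{ord}\phi^*D\quad\text{for all arcs }\phi .$$
These covers are classified by a quotient $\pi_1(X,\gamma D)$ of $\pi_1(U)$; compare [Hi]. In the setting of [KS], the abelianization of $\pi_1(X,D)$ is the group studied there.

We consider subvarieties of the following kind.

> **(∗)** $L$ is an ample line bundle on $X$, and $Y$ is the zero scheme of $s\geq 1$ sections $y_1,\dots,y_s\in H^0(X,L(D))$. It is smooth and irreducible of dimension $n-s\ge1$, and is not contained in $D$.

Such a $Y$ lies in $X_{\rm sm}$, since it is regular and cut out by $s$ equations. Put $Y^\circ=Y\setminus D$ and $D_Y=D|_Y$. Nothing is assumed about the singularities of $D$ or $D_Y$.

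For example, fix a projective embedding and an integer $e\geq 1$ such that $L=\mathcal O(e)(-D)$ is ample. By Bertini's theorem, $n-1$ general hypersurfaces of degree $e$ cut out a curve satisfying (∗).

**Theorem A.** *Assume* (∗).

1. *The map $\pi_1(Y^\circ)\to\pi_1(X,D)$ is surjective.*
2. *Let $\mathcal F$ be a lisse sheaf of finite $\mathbb Z/\ell^m$-modules, or a lisse $\overline{\mathbb Q}_\ell$-sheaf, on $U$. If $\mathcal F$ is bounded by $D$, then $H^i(U,\mathcal F)\to H^i(Y^\circ,\mathcal F)$ is bijective for $i<\dim Y$ and injective for $i=\dim Y$.*

For $X=\mathbb P^n$ the condition on the degree is $e>\deg D$. It cannot be weakened to $e\ge\deg D$ (§7).

**Corollary.** *Deligne's question has a positive answer. One smooth curve works for all ranks and all $\ell\neq p$, and it suffices to bound the largest slopes rather than the Swan conductors.*

The next theorem solves the second problem.

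**Theorem B.** *There is a divisor $\Theta$, depending only on $(X,D)$, with the following property. Assume* (∗) *and $\dim Y\ge2$. Let $0<\varepsilon\le1$ be rational, with $\varepsilon L-\Theta$ ample.*

1. *Every cover of $Y^\circ$ bounded by $D_Y$ extends uniquely to a cover of $U$ bounded by $(1+\varepsilon)D$. More precisely, there are natural surjections*
$$\pi_1(Y^\circ)\twoheadrightarrow\pi_1(X,(1+\varepsilon)D)\twoheadrightarrow\pi_1(Y,D_Y)\twoheadrightarrow\pi_1(X,D).$$
2. *Let $r\ge1$, and suppose that $\varepsilon r m_i<1$ for every multiplicity $m_i$ of $D$. Let $\Lambda=\overline{\mathbb Q}_\ell$ or $\overline{\mathbb F}_\ell$. Then restriction is an equivalence from lisse $\Lambda$-sheaves of rank $\le r$ on $U$ bounded by $D$ to lisse $\Lambda$-sheaves of rank $\le r$ on $Y^\circ$ bounded by $D_Y$.*

For hypersurfaces of large degree $e$ one can take $\varepsilon=O(1/e)$. Thus (2) holds as soon as $e$ exceeds a constant times $r$. The case $r=1$ recovers [KS, Theorem 1.1] over $k$ in large degree, without its normal crossings and transversality assumptions.

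One might expect $\pi_1(Y,D_Y)\to\pi_1(X,D)$ itself to be an isomorphism for large $e$. This is false, and the error in Theorem B(1) has the correct order.

**Theorem C.** *Let $X=\mathbb P^n$ with $n\ge3$, let $H$ be a hyperplane, and let $D=3H$. For every smooth hypersurface $Y$ of degree $e\ge5$, there is a cover of $Y^\circ$ bounded by $D_Y$ that is not the restriction of any cover bounded by $(1+\frac1{9e})D$. In particular, $\pi_1(Y,D_Y)\to\pi_1(X,D)$ is not injective.*

### 1.3. Method

We adjoin the fractions $y_i/d$, where $d$ is an equation of $D$, to obtain a new compactification $X'$ of $U$. In $X'$, the variety $Y$ is still an ample complete intersection. Moreover, every cover bounded by $D$ is formally constant in the directions normal to $Y$, even at the boundary. This makes the classical proofs of the Lefschetz theorems available.

Measuring ramification by dilatations is an idea of Abbes and Saito [AS], [Sa]. Proposition 2.3 is an elementary counterpart of results on restriction to curves in [Sa] and [Hu]. The principle that enough positivity can replace transversality goes back to Nori [No]. The algebraization in §5 follows Grothendieck [SGA2].

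Besides standard facts on étale cohomology, we use the following results.

* **Connectedness** [FL, Theorem 2.1]. Let $Z$ be an irreducible projective variety with a finite map to a projective space. The preimage of a linear subspace of codimension $<\dim Z$ is connected.
* **Regular base change.** For prime-to-$p$ torsion sheaves on noetherian $k$-schemes, $Rj_*$ for an open immersion $j$ commutes with base change by a regular morphism. This follows from smooth base change [SGA4, XVI] and Popescu's theorem [Po].
* **Enriques–Severi–Zariski** [Ha, III.7.8]. If $Z$ is normal and projective of dimension $\ge2$ and $L$ is ample, then $H^1(Z,L^m)=0$ for $m\ll0$.
* **Excellence.** Let $A$ be a finitely generated $k$-algebra and $\hat A$ its completion along an ideal. Then $A\to\hat A$ is regular. In particular, $\hat A$ is normal if $A$ is.

## 2. Ramification and Taylor series

Let $A$ be a localization of an étale $k[x_1,\dots,x_n]$-algebra. We call the $x_i$ *coordinates*. There is a unique $k$-algebra homomorphism
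$$\tau_x:A\to A[[\xi_1,\dots,\xi_n]],\qquad \tau_x(f)=\sum_\alpha\partial_x^{[\alpha]}f\cdot\xi^\alpha,$$
with $\partial_x^{[0]}=\mathrm{id}$ and $\tau_x(x_i)=x_i+\xi_i$. By uniqueness it is compatible with étale extensions and with automorphisms fixing $x$.

Let $\psi,\psi'$ be $k$-homomorphisms from $A$ to a $J$-adically complete ring that agree modulo $J$. Then
$$\psi'(f)=\sum_\alpha\psi(\partial_x^{[\alpha]}f)\,(\psi'(x)-\psi(x))^\alpha. \tag{2.1}$$
Indeed, both sides are homomorphisms, and they agree modulo $J$ and on $x$.

Similarly, $f(t)\mapsto f(t+\xi)$ defines $\tau_t:K\to K[[\xi]]$. It extends uniquely to finite separable extensions of $K$.

**Lemma 2.1.** *Let $F/F_0$ be a finite field extension and $v$ a discrete real valuation of $F$. Let $\mathcal O_0$ be the valuation ring of $F_0$, with uniformizer $\varpi$. Let $\tau=\sum\partial^{[\alpha]}\xi^\alpha:F\to F[[\xi]]$ be a ring homomorphism with $\partial^{[0]}=\mathrm{id}$ and $\tau(\mathcal O_0)\subset\mathcal O_0[[\xi]]$. Let $\gamma\ge v(\varpi)$.*

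*Suppose that, for each $f$ in a set generating $F$ over $F_0$, the numbers $v(\partial^{[\alpha]}f)+\gamma|\alpha|$ are bounded below. Then*
$$v(\partial^{[\alpha]}f)\ge v(f)-\gamma|\alpha|\quad\text{for all }f\in F\text{ and all }\alpha.$$

*Proof.* The elements with the boundedness property form a subring of $F$. It contains $\mathcal O_0$. It contains $1/\varpi$, because $\tau(1/\varpi)\in\varpi^{-1}\mathcal O_0[[\xi/\varpi]]$. Hence it is $F$.

For $\gamma'>\gamma$ put $w(f)=\min_\alpha\big(v(\partial^{[\alpha]}f)+\gamma'|\alpha|\big)$. The Gauss norm is multiplicative, so $w(fg)=w(f)+w(g)$. Also $w\le v$. Applying this inequality to $f$ and $1/f$ gives $w=v$. Now let $\gamma'$ tend to $\gamma$. ∎

For a finite Galois extension $K'/K$, define $c(K')$ by the formula used for $c_\phi$. Normalize the valuation by $v(t)=1$. The next lemma is a form of the classical description of the last ramification break; compare the appendix of [De].

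**Lemma 2.2.** *Let $\gamma\ge1$. Then $c(K')\le\gamma$ if and only if $v(\partial_t^{[j]}f)\ge-j\gamma$ for all $f\in\mathcal O_{K'}$ and all $j\geq 0$.*

*Proof.* We may assume $K'\ne K$. Write $\mathcal O_{K'}=k[[z]]$ and $t=P(z)$. Among the elements $z-\sigma z$, for $1\ne\sigma\in\operatorname{Gal}(K'/K)$, let $a$ be one of largest valuation. Put $b=a\prod_{\sigma\ne1}(z-\sigma z)$. The formula for the Herbrand function [Se, IV §3, Lemma 3] gives $c(K')=v(b)$.

By Weierstrass preparation, $P(T)-t$ is a unit times $\prod_\sigma(T-\sigma z)$. Therefore
$$Q(T):=\frac{P(z+aT)-t}{b}=\upsilon(T)\cdot T\prod_{\sigma\ne1}\Big(1+\frac{aT}{z-\sigma z}\Big),$$
where $\upsilon\in\mathcal O_{K'}[[T]]$ reduces to a nonzero constant. So the reduction of $Q$ is a polynomial of degree $\ge2$ with nonzero linear term.

The compositional inverse $Q^{-1}$ thus has coefficients in $\mathcal O_{K'}$. Its reduction is not a polynomial, since degrees multiply under composition. Hence infinitely many of its coefficients are units.

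The homomorphism $f(z)\mapsto f\big(z+aQ^{-1}(\xi/b)\big)$ restricts to $\tau_t$ on $K$, so it is $\tau_t$ on $K'$. Consequently $v(\partial_t^{[j]}f)\ge-j\,c(K')$ for all $f\in\mathcal O_{K'}$. Also $v(\partial_t^{[j]}z)=v(a)-j\,c(K')$ for infinitely many $j$. These two facts give the two implications. ∎

**Proposition 2.3.** *Let $V\to U$ be a connected Galois cover, and let $\pi:Z\to X$ be the normalization of $X$ in $k(V)$. For rational $\gamma\ge1$, the following are equivalent.*

* (a) *$V$ is bounded by $\gamma D$.*
* (b) *The inequality $c_\phi(V)\le\gamma\operatorname{ord}\phi^*D$ holds for the arcs given by smooth algebraic curves in $X_{\rm sm}$ meeting $D_{\rm red}$ transversally at a smooth point.*
* (c) *For each prime divisor $E\subset Z$ above $D$, and coordinates $x$ at the generic point of $\pi(E)$,*
$$v_E(\partial_x^{[\alpha]}f)\ge-\gamma|\alpha|\,v_E(D)\qquad\text{for all }f\in\mathcal O_{Z,E}\text{ and all }\alpha.$$

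Condition (c) does not depend on the coordinates. By (2.1), a change of coordinates substitutes for $\xi$ power series with integral coefficients and no constant term.

*Proof.* Write $\gamma=a/b$ with positive integers $a,b$. Clearly (a) implies (b).

(c)⇒(a). Let $\phi$ be an arc. Choose an affine open $\operatorname{Spec}A\subset X_{\rm sm}$ containing it, with coordinates $x$ and an equation $d$ of $D$. Let $B$ be the normalization of $A$ in $k(V)$. The operators $\partial_x^{[\alpha]}$ preserve $B[1/d]$. Since $B$ is normal, (c) gives
$$d^{a|\alpha|}(\partial_x^{[\alpha]}f)^b\in B\qquad(f\in B).$$

Lift $\phi$ to $\psi:B\to\mathcal O_{K'}$, where $K'$ is the Galois extension of $K$ generated by $\psi(B)$. Apply (2.1) to $\psi$ and $\tau_t\psi$ on $B[1/d]$. As $\tau_t\psi(x_i)-\psi(x_i)\in\xi k[[t,\xi]]$, we get
$$v(\partial_t^{[j]}\psi(f))\ge-j\gamma\operatorname{ord}\phi^*D\qquad(f\in B).$$
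Lemmas 2.1 and 2.2 now give $c(K')\le\gamma\operatorname{ord}\phi^*D$.

(b)⇒(c). Suppose (c) fails for $E$, $f$ and some $\alpha$ with $|\alpha|=j$. For general $\lambda\in k^n$, the function
$$g=d^{aj}\Big(\sum_{|\alpha|=j}\lambda^\alpha\partial_x^{[\alpha]}f\Big)^b$$
has a pole along $E$, and the vector field $\sum\lambda_i\partial/\partial x_i$ is generically transversal to $\pi(E)$.

Choose a general closed point $z\in E$. Then $f$ and $1/g$ are regular at $z$, and $1/g$ vanishes there. The arc $x=x(\pi(z))+\lambda t$ through $\pi(z)$ is of the type allowed in (b). Since the Galois group is transitive on the fibres of $\pi$, this arc lifts to a local homomorphism $\psi:\mathcal O_{Z,z}\to\mathcal O_{K'}$.

By (2.1), $\psi(g)=\psi(d)^{aj}(\partial_t^{[j]}\psi(f))^b$. This is integral by (b) and Lemma 2.2. But $\psi(1/g)$ lies in the maximal ideal, a contradiction. ∎

We record the case $\gamma=1$. If $V$ is bounded by $D$, then, in the notation of the proof,
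$$d^{|\alpha|}\,\partial_x^{[\alpha]}B\subset B\quad\text{for all }\alpha. \tag{2.2}$$

## 3. A second compactification

Assume (∗). Regard $y_i$ as a rational section $u_i$ of $L$ with poles bounded by $D$. Put
$$S=\bigoplus_{m\ge0}H^0(X,L^m),\qquad R=S[u_1,\dots,u_s]\subset\bigoplus_{m\ge0}H^0(X,L^m(mD)),$$
where the $u_i$ have degree one. Let
$$X'=\operatorname{Proj}R.$$
This is an integral projective variety.

The open subset $X'\setminus V(S_+)$ maps to $X=\operatorname{Proj}S$. Let $\operatorname{Spec}A\subset X$ be an affine open on which $L$ is trivialized and $D$ has an equation $d$. The $y_i$ become elements of $A$, and the preimage of $\operatorname{Spec}A$ is $\operatorname{Spec}A'$, where
$$A'=A[u_1,\dots,u_s]\subset A[1/d],\qquad u_i=y_i/d.$$
In particular there is an open immersion $j:U\to X'$.

An *adapted chart* is such an affine open, contained in $X_{\rm sm}$ and meeting $Y$, together with coordinates of the form $(x_1,\dots,x_{n-s},y_1,\dots,y_s)$. Adapted charts cover $Y$. On an adapted chart put $A_0=A/(y)$, and let $d_0\in A_0$ be the image of $d$.

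The sequence $d,y_1,\dots,y_s$ is regular at the points of $Y\cap D$. So $d$ is a non-zero-divisor in the quotient of the polynomial ring $A[u]$ by the elements $du_i-y_i$. Hence
$$A'=A[u]/(du_i-y_i)_i,\qquad A'/(u)=A_0 .$$
The $u_i$ have no common zero on $V(S_+)$, nor above $X\setminus Y$. Thus **$Y$ is the zero scheme of $u_1,\dots,u_s$ in $X'$.**

It follows that $X'\setminus Y$ is a union of $s$ affine opens. Also, suitable powers of the $u_i$ are linear forms in a projective embedding of $X'$. So $Y$ is set-theoretically the intersection of $X'$ with $s$ hyperplanes.

Since $A_0$ is étale over $k[x]$, the $(y)$-adic completion $\hat A$ has a unique section $\rho:A_0\to\hat A$ with $\rho(x_i)=x_i$. It identifies $\hat A$ with $A_0[[y]]$. The $(u)$-adic completion of $A'$ is therefore
$$\mathcal A=A_0[[y,u]]/(y_i-du_i)_i=A_0[[u]].$$
We have $d-d_0\in(y)\mathcal A=d\,(u)\mathcal A$, so
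$$d_0\in d\cdot\mathcal A^\times. \tag{3.1}$$

Let $\iota:\operatorname{Spec}\mathcal A\to X'$ be the natural map, and let $\mathrm{pr}:\operatorname{Spec}\mathcal A\to Y$ be the map induced by $\rho$. Both are regular morphisms. By (3.1),
$$\iota^{-1}(U)=\mathrm{pr}^{-1}(Y^\circ)=\operatorname{Spec}\mathcal A[1/d].$$

**Proposition 3.1.** *Let $V\to U$ be a connected Galois cover with group $G$, bounded by $D$. Then $\iota^*V$ and $\mathrm{pr}^*(V|_{Y^\circ})$ are isomorphic $G$-torsors over $\mathcal A[1/d]$.*

*Proof.* Let $B$ be the normalization of $A$ in $k(V)$. The ring $B\otimes_A\mathcal A$ is finite over $\mathcal A$, hence $(u)$-adically complete. By (2.2), the formula
$$f\longmapsto\sum_{\beta\in\mathbb N^s}d^{|\beta|}\partial_y^{[\beta]}f\otimes(-u)^\beta$$
defines a $G$-equivariant ring homomorphism $B\to B\otimes_A\mathcal A$.

It sends $f\in A$ to $\sum\partial_y^{[\beta]}f\cdot(-y)^\beta$, which is the constant term of $f$ in $A_0[[y]]$. So it induces an equivariant map of $\mathcal A$-algebras
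$$(B\otimes_AA_0)\otimes_{A_0}\mathcal A\longrightarrow B\otimes_A\mathcal A .$$
After inverting $d$, this is a morphism of $G$-torsors, hence an isomorphism. ∎

## 4. Proof of Theorem A and the Corollary

*Proof of Theorem A.* We first prove (2). By passage to the limit, it suffices to treat finite coefficients. Then $\mathcal F$ is trivialized by a connected Galois cover bounded by $D$. Let $j_Y:Y^\circ\to Y$ be the inclusion.

*Step 1. The base change map $(Rj_*\mathcal F)|_Y\to Rj_{Y*}(\mathcal F|_{Y^\circ})$ is an isomorphism.*

Work on an adapted chart. Let $\sigma:\operatorname{Spec}A_0\to\operatorname{Spec}\mathcal A$ be the section $u=0$, and let $\tilde\jmath$ be the inclusion of $\operatorname{Spec}\mathcal A[1/d]$. For a sheaf $\mathcal G$ on $\operatorname{Spec}\mathcal A[1/d]$, consider the base change map
$$\sigma^*R\tilde\jmath_*\mathcal G\to Rj_{Y*}\sigma^*\mathcal G .$$
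It is an isomorphism for $\mathcal G=\mathrm{pr}^*(\mathcal F|_{Y^\circ})$, because $\mathrm{pr}$ is regular and $\mathrm{pr}\circ\sigma$ is the identity of $\operatorname{Spec}A_0$. By Proposition 3.1 it is then an isomorphism for $\mathcal G=\iota^*\mathcal F$. Since $\iota$ is regular and $\iota\sigma$ is the inclusion of $\operatorname{Spec}A_0$ in $X'$, Step 1 follows.

*Step 2. We have $H^i_c(X'\setminus Y,Rj_*\mathcal F)=0$ for $i\le n-s$.*

Since $U$ is smooth, Verdier duality identifies the dual of this group with
$$H^{2n-i}(X'\setminus Y,\ j_!\mathcal F^\vee(n)).$$
The variety $X'\setminus Y$ is a union of $s$ affine opens. By Artin vanishing and Mayer–Vietoris, its cohomological dimension is at most $n+s-1$. This proves Step 2.

By Step 1 there is a long exact sequence
$$H^i_c(X'\setminus Y,Rj_*\mathcal F)\to H^i(U,\mathcal F)\to H^i(Y^\circ,\mathcal F)\to H^{i+1}_c(X'\setminus Y,Rj_*\mathcal F).$$
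Step 2 now gives (2).

For (1), let $f:V\to U$ be a connected cover bounded by $D$. Apply (2) with $i=0$ to $f_*(\mathbb Z/\ell)$. It shows that $V|_{Y^\circ}$ is connected. As this holds for every such $V$, the map in (1) is surjective. ∎

*Proof of the Corollary.* We may assume $\dim U_0\ge2$. By Chow's lemma, there is a birational morphism $X\to X_0$, with $X$ normal and projective, that is an isomorphism over a dense open $U_1\subset U_0$. If $X_0$ is projective, take $X=X_0$ and $U_1=U_0$.

Choose an effective Cartier divisor $\Delta$ whose support contains $X\setminus U_1$. Let $D$ be the sum of $\Delta$ and the pullback of $D_0$.

Suppose the slopes of $\mathcal F$ on curves are bounded by $D_0$. This holds in particular if its Swan conductors are. Every finite quotient of its monodromy group then satisfies Proposition 2.3(b) with $\gamma=1$. So $\mathcal F|_U$ is a representation of $\pi_1(X,D)$.

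Take any curve $Y$ satisfying (∗). By Theorem A and the surjectivity of $\pi_1(U)\to\pi_1(U_0)$, the curve $Y\cap U_1$ preserves the monodromy group of every such $\mathcal F$. It is closed in $U_0$ when $X_0$ is projective. ∎

**Remarks.** (i) A general hypersurface section of large degree contains such a curve. This answers the question in the form stated in [HT]. Only curves in $X_{\rm sm}$ were used, so we also obtain the sharper form proposed at the end of [ES, §5].

(ii) Theorem A reduces Deligne's finiteness theorem for lisse sheaves over finite fields [EK] directly to curves, as was hoped in [EKi, §7]. An irreducible sheaf is determined up to twist by its geometric monodromy representation, which is semisimple. For bounded ramification, that representation is determined by its restriction to one fixed curve, defined over a finite extension. In bounded rank, Lafforgue's theorem [La] leaves finitely many possibilities.

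## 5. Extending covers

**Proposition 5.1.** *Assume* (∗) *and $\dim Y\ge2$. Let $W\to Y^\circ$ be a connected Galois cover with group $G$, bounded by $D_Y$. Then $W$ is the restriction of a connected Galois cover $V\to U$ with group $G$.*

*Proof.* Let $\overline W$ be the normalization of $Y$ in $k(W)$, and let $\mathcal B$ be the direct image of $\mathcal O_{\overline W}$ on $Y$. In this section and the next, $B$ denotes the ring of sections of $\mathcal B$ on an adapted chart. It is a normal domain, finite over $A_0$. By (2.2) applied to $(Y,D_Y)$,
$$d_0^{|\alpha|}\,\partial_x^{[\alpha]}B\subset B. \tag{5.1}$$
Let $\mathfrak X$ be the formal completion of $X'$ along $Y$, with ideal of definition $I=(u)$. We write $(m)$ for the twist by $L^m$.

*Step 1. Extension to $\mathfrak X$.*

Over the open formal subscheme with underlying space $Y^\circ$, the étale cover $W$ lifts uniquely, together with its $G$-action. On an adapted chart, the ring of this lift is
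$$C=B[1/d_0][[u]]=B[1/d_0][[y]].$$
The inclusion of the coefficients is the unique extension $\rho:B[1/d_0]\to C$ of $\rho$ that lifts the identity. Consider the $G$-stable subring
$$\rho(B)\mathcal A=B\otimes_{A_0}\mathcal A=B[[u]]\subset C.$$

We claim that it does not depend on the coordinates. Let $\rho'$ come from a second adapted chart on the same open set. Then
$$\rho'(x_i)-\rho(x_i)\in(y)\mathcal A=d_0\,I\mathcal A .$$
By (2.1) and (5.1), $\rho'(B)\subset\rho(B)\mathcal A$. The claim follows by symmetry.

These subrings therefore glue to a coherent $\mathcal O_{\mathfrak X}$-algebra $\mathfrak B$ with $G$-action. Since the $u_i$ are global sections of $L$,
$$I^j\mathfrak B/I^{j+1}\mathfrak B=\mathcal B(-j)\otimes_kk[u]_j, \tag{5.2}$$
where $k[u]_j$ is the space of forms of degree $j$ in $s$ variables.

*Step 2. For $m\gg0$, the sheaf $\mathfrak B(m)$ is globally generated.*

The space $\mathsf H=\bigoplus_{m\in\mathbb Z}H^1(Y,\mathcal B(m))$ is finite dimensional, by Serre vanishing and the Enriques–Severi–Zariski lemma on $\overline W$. This is where we use $\dim Y\ge2$.

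For $j\ge1$ put $P_j=\bigoplus_mH^0\big((\mathfrak B/I^j\mathfrak B)(m)\big)$. By (5.2), the obstruction to lifting from $P_j$ to $P_{j+1}$ is a map
$$\delta_j:P_j\to\mathsf H\otimes k[u]_j .$$
Multiplication by $u_i$ maps $P_j$ to $P_{j+1}$ and commutes with the obstruction maps. So the images of the $\delta_j$ form a submodule of the noetherian $k[u]$-module $\mathsf H\otimes k[u]$. Choose $j_0$ such that
$$\delta_j(P_j)=k[u]_{j-j_0}\cdot\delta_{j_0}(P_{j_0})\qquad(j\ge j_0).$$

A homogeneous element of $P_j$, with $j>j_0$, can then be changed by an element of $k[u]_{j-j_0}P_{j_0}$ of the same degree so that it lifts to $P_{j+1}$. The change vanishes modulo $I^{j-j_0}$. Iterate and pass to the limit. We find that each element of degree $m$ in $P_{j_0+1}$ is congruent modulo $I$ to a section of $\mathfrak B(m)$.

By Serre vanishing, $P_{j_0+1}\to P_1$ is surjective in large degrees. Hence $H^0(\mathfrak B(m))\to H^0(\mathcal B(m))$ is surjective for $m\gg0$. Nakayama's lemma completes Step 2.

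*Step 3. The ring $M=\bigoplus_{m\ge0}H^0(\mathfrak X,\mathfrak B(m))$ is a graded domain, finite over its subring $R$.*

The rings $B[[u]]$ are domains containing $A'$, and the restriction maps between charts are injective. So $M$ is a domain containing $R$.

Filter $M$ by the powers of $I$. In each degree this filtration is finite, by (5.2) and the vanishing of $H^0(\mathcal B(m))$ for $m<0$. The associated graded module embeds in
$$\Big(\bigoplus_{m\ge0}H^0(Y,\mathcal B(m))\Big)\otimes_kk[u].$$
This is a finite module over the noetherian ring $S\otimes_kk[u]$. Lifting homogeneous generators shows that $M$ is finite over $R$.

*Step 4. Algebraization.*

Let $F$ be the field of homogeneous fractions of degree zero of $M$. It is finite over $k(X)$ and carries an action of $G$. On each adapted chart it embeds in $\operatorname{Frac}B[[u]]$.

Let $Z'$ be the normalization of $X'$ in $F$, and let $B'$ be its coordinate ring over $A'$. Since $B[[u]]$ is normal, it contains $B'$. By Step 3, the homogeneous elements of $M$, written in the trivialization of $L$, belong to $B'$. By Step 2, the map
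$$B'\otimes_{A'}\mathcal A\longrightarrow B[[u]] \tag{5.3}$$
is therefore surjective.

The source of (5.3) is the $(u)$-adic completion of $B'$. It is normal and finite over $\mathcal A$. The kernel is a prime ideal lying over $(0)\subset\mathcal A$, hence a minimal prime. So (5.3) is the projection onto a direct factor.

Reducing modulo $I$, we obtain an open and closed immersion
$$\overline W\hookrightarrow Z'\times_{X'}Y.$$
The target is connected, by the connectedness theorem. Hence this immersion is an isomorphism. The complementary factor in (5.3) vanishes modulo $I$, so it is zero.

Thus (5.3) is a $G$-equivariant isomorphism. In particular $[F:k(X)]=|G|$ and $G$ acts faithfully on $F$. So $F/k(X)$ is Galois with group $G$.

*Step 5. The map $Z'\to X'$ is étale over $U$.*

Let $\eta$ be the generic point of a prime divisor of $U$. Its closure in $X'$ has dimension $n-1\ge s$, so it meets $Y$. By flatness, $\eta$ lies in the image of $\operatorname{Spec}\mathcal A[1/d]$ for some adapted chart.

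By (5.3) and (3.1), $Z'$ becomes étale over $\mathcal A[1/d]$. By flat descent it is étale above $\eta$. Purity of the branch locus shows that $V=Z'\times_{X'}U$ is étale over $U$. Step 4 gives $V|_{Y^\circ}=W$. ∎

## 6. The ramification of the extension

It remains to bound the ramification of $V$ at the generic points of $D$. These points are not visible on $\mathfrak X$. We reach them through the finiteness of $M$ over $R$.

Choose an ample effective Cartier divisor $N$ on $X$, containing no component of $D$, such that $X\setminus N$ is smooth and has coordinates $t_1,\dots,t_n$. This is possible because some smooth open set with coordinates contains all the generic points of $D$.

**Lemma 6.1.** *There is an integer $a\ge1$ such that, on every affine open $\operatorname{Spec}A\subset X_{\rm sm}$ where $N$ has an equation $g$,*
$$g^{a|\alpha|}\,\partial_t^{[\alpha]}A\subset gA\qquad(\alpha\ne0).$$

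*Proof.* The assertion is local, passes to localizations, and persists when $a$ increases. So it suffices to treat one affine open with coordinates $x$. Write
$$\tau_x(t)-t=J\eta+\sum_{|\alpha|\ge2}c_\alpha\eta^\alpha,$$
where $\eta$ denotes the Taylor variables. The matrix $J$ is invertible over $A[1/g]$. Since $\tau_x(1/g)\in g^{-1}A[[\eta/g]]$, there is $b\ge1$ such that $g^bJ^{-1}$ and all the vectors $g^{b|\alpha|}c_\alpha$ have entries in $A$.

By (2.1), $\tau_t(x)-x$ is the solution $\eta(\xi)$ of $\xi=J\eta+\sum c_\alpha\eta^\alpha$. Put $\eta=g^{3b}\eta'$ and $\xi=g^{4b}\xi'$. The equation becomes
$$g^bJ^{-1}\xi'=\eta'+\sum_{|\alpha|\ge2}g^{3b(|\alpha|-1)}J^{-1}c_\alpha\,\eta'^\alpha .$$
All its coefficients lie in $A$, since $3(|\alpha|-1)\ge|\alpha|+1$. So the entries of $\eta'$ lie in $(\xi')A[[\xi']]$. Another application of (2.1) proves the lemma with $a=4b$. ∎

Put
$$\Theta=D+aN.$$
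This divisor is independent of $L$, $Y$ and $W$.

**Proposition 6.2.** *If $\varepsilon>0$ is rational and $\varepsilon L-\Theta$ is ample, then the cover $V$ constructed in Proposition 5.1 is bounded by $(1+\varepsilon)D$.*

*Proof.* Keep the notation of §5. For an effective Cartier divisor $\Gamma$ on $X$, let $F(\Gamma)$ be the set of $f\in F$ that define global sections of $\mathfrak B\otimes\mathcal O_X(\Gamma)$. This means that $hf\in B[[u]]$ on every adapted chart where $\Gamma$ has an equation $h$.

*Claim 1. If $f\in F(mN)$, then $\partial_t^{[\alpha]}f\in F(mN+|\alpha|\Theta)$.*

Work on an adapted chart where $N$ has an equation $g$, and write $z=(x,y)$. The domain $C=B[1/d_0][[y]]$ is the completion along $W$ of the coordinate ring $B'[1/d]$ of $V$. The map $\tau_z$ extends continuously to $C$. It acts by $\tau_x$ on the coefficients and translates the variables $y_i$. Its extension to $\operatorname{Frac}C$ restricts to $\tau_z$ on $F$.

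Consider the continuous homomorphism
$$\theta:C\to C[[\xi]],\qquad\theta(h)=\sum_\alpha d^{|\alpha|}\partial_z^{[\alpha]}h\cdot\xi^\alpha .$$
By (5.1) and (3.1), $\theta(B)\subset B[[u,\xi]]$. Also $\theta(d)=d\upsilon$ with $\upsilon\in1+(\xi)A[[\xi]]$. Hence
$$\theta(u_i)=\theta(y_i)/\theta(d)=(u_i+\xi_{y_i})\,\upsilon^{-1},$$
where $\xi_{y_i}$ is the variable attached to $y_i$. By continuity, $\theta(B[[u]])\subset B[[u,\xi]]$. In other words,
$$d^{|\alpha|}\partial_z^{[\alpha]}B[[u]]\subset B[[u]]. \tag{6.1}$$

Now consider the homomorphism
$$\theta':F\to F[[\xi]],\qquad \theta'(h)=\sum_\alpha(dg^a)^{|\alpha|}\partial_t^{[\alpha]}h\cdot\xi^\alpha .$$
By Lemma 6.1, $\theta'(h)-h\in dg\,(\xi)A[[\xi]]$ for $h\in A$. We use this twice.

Taking $h=z_i$ and applying (2.1) and (6.1), we see that $\theta'$ maps $F\cap B[[u]]$ into $B[[u,\xi]]$. Taking $h=g$, we see that $\theta'(g)$ is $g$ times a unit of $A[[\xi]]$. Applying $\theta'$ to $g^mf$ therefore gives $g^m\theta'(f)\in B[[u,\xi]]$. This is Claim 1.

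Now let $E$ be a prime divisor above $D$ in the normalization of $X$ in $F$. Let $\eta\in X$ be the generic point of its image.

*Claim 2. If $f\in F(\Gamma)$, and $\lambda>0$ is rational with $\lambda L-\Gamma$ ample, then*
$$v_E(f)\ge-v_E(\Gamma)-\lambda v_E(D).$$

Trivialize $L$ at $\eta$. By the definition of $R$, elements of $R_j$ have valuation at least $-jv_E(D)$. Every element of $M_j$ satisfies a monic homogeneous equation over $R$, so it obeys the same bound.

Choose $b\geq 1$ such that $b\lambda$ is an integer and $L^{b\lambda}(-b\Gamma)$ has a section $\sigma$ generating it at $\eta$. Then $f^b\sigma\in M_{b\lambda}$. Hence $bv_E(f)+bv_E(\Gamma)\ge-b\lambda v_E(D)$, which is Claim 2.

To finish, let $f\in F(mN)$ and choose $m'>0$ with $m'L-mN$ ample. Apply Claim 2 to $\partial_t^{[\alpha]}f$, with $\Gamma=mN+|\alpha|\Theta$ and $\lambda=m'+\varepsilon|\alpha|$. Since $v_E(N)=0$, we get
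$$v_E(\partial_t^{[\alpha]}f)\ge-\big((1+\varepsilon)|\alpha|+m'\big)\,v_E(D).$$

The sets $F(mN)$ generate $F$ over $k(X)$. Indeed, $L^{-j}(mN)$ has a nonzero section $\sigma$ for $m\gg0$, and then $M_j\sigma\subset F(mN)$.

Lemma 2.1, applied with $F_0=k(X)$ and $\gamma=(1+\varepsilon)v_E(D)$, now gives condition (c) of Proposition 2.3 for the bound $(1+\varepsilon)D$. ∎

*Proof of Theorem B.* The class
$$L-D=(1-\varepsilon)L+(\varepsilon L-\Theta)+aN$$
is ample. So $Y$ also satisfies (∗) for the divisor $2D$ and the line bundle $L(-D)$. By Theorem A, $\pi_1(Y^\circ)$ surjects onto $\pi_1(X,2D)$, and hence onto $\pi_1(X,(1+\varepsilon)D)$.

By Propositions 5.1 and 6.2, the kernel of the latter surjection dies in every finite quotient of $\pi_1(Y,D_Y)$. This gives the middle map in (1). The last map exists because arcs of $Y$ are arcs of $X$. This proves (1).

For (2), restriction is fully faithful by Theorem A. Let $\mathcal G$ be a sheaf of rank $\le r$ on $Y^\circ$ bounded by $D_Y$. By (1), it extends to a sheaf $\mathcal F$ on $U$ bounded by $(1+\varepsilon)D$.

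Let $\phi$ be a transversal arc as in Proposition 2.3(b), centred on a component of $D$ of multiplicity $m_i$. Then
$$c_\phi(\mathcal F)\le(1+\varepsilon)m_i<m_i+1/r .$$
By the Hasse–Arf theorem, each slope times its multiplicity is an integer [Ka, 1.9]. So $c_\phi(\mathcal F)$ has denominator at most $r$, and therefore $c_\phi(\mathcal F)\le m_i$.

Proposition 2.3, applied to each finite quotient of the monodromy group, shows that $\mathcal F$ is bounded by $D$. ∎

## 7. Sharpness

Let $X=\mathbb P^n$, and identify $X\setminus H$ with $\operatorname{Spec}k[x_1,\dots,x_n]$. For an arc $\phi$ centred on $H$, put
$$\nu=\operatorname{ord}\phi^*H=-\min_iv(x_i)\geq 1 .$$

**The degree in Theorem A.** Let $D=eH$ with $p\mid e$, and let $P$ be a general polynomial of degree $e$. The cover $z^p-z=P$ is connected. On any arc, its slope is either zero or an integer prime to $p$ and at most $e\nu$. So the slope is at most $e\nu-1$, and the cover is bounded by $D$. It splits on the smooth hypersurface $P=0$, whose degree equals $\deg D$.

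*Proof of Theorem C.* Let $P(x)$ be an equation of $Y^\circ$, with leading form $P_e$. Let $q$ be a large power of $p$. Put $j=\lfloor q/e\rfloor$, and let $m$ be the largest integer prime to $p$ with $m<q+j/2$. Then $(m-1)/q$ tends to $1+\frac1{2e}$ as $q$ grows. We may therefore assume
$$q>e+1,\qquad je\le m\le2q,\qquad \frac{m-1}{q}>1+\frac1{3e}.$$

Let $Q$ be the form of degree $e$ with $Q(w)^q=P_e(w_1^q,\dots,w_n^q)$. Put $f=Q^jw_1^{m-je}$, a form of degree $m$. Define a cover $V\to\mathbb A^n$ by
$$w_i^q-w_i=x_i\quad(1\le i\le n),\qquad z^p-z=f(w).$$

*An upper bound for the conductor.* Fix an arc $\phi$ and a number $\kappa\ge0$. Suppose that, for every geometric point $(w,z)$ of $V$ above the generic point of $\phi$, all coefficients of the polynomial $f(w+T)$ in $T=(T_1,\dots,T_n)$ have valuation $\ge-\kappa$. We claim that
$$c_\phi(V)\le\gamma:=1+\nu+\kappa. \tag{7.1}$$

Give a series $\sum a_i\xi^i$ the weight $\inf_i(v(a_i)+i\gamma)$, and write $\Delta=\tau_t-\mathrm{id}$. The coefficient of $\xi^b$ in $\Delta x_i$ has valuation at least $-\nu-b$. So $\Delta x_i$ has weight $\ge\kappa$. The same then holds for
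$$\Delta w_i=-\sum_{b\ge0}(\Delta x_i)^{q^b}.$$
Hence $\Delta f=f(w+\Delta w)-f(w)$ has weight $\ge0$, and so does $\Delta z=-\sum_{b\ge0}(\Delta f)^{p^b}$.

The coordinates of the points $(w,z)$ generate the splitting field of $\phi^*V$. Lemmas 2.1 and 2.2 give (7.1).

*The cover $V$ is bounded by $4H$.* We have $v(w_i)\ge-\nu/q$. So (7.1) applies with $\kappa=m\nu/q\le2\nu$. It gives $c_\phi(V)\le1+3\nu\le4\nu$.

*The restriction $V|_{Y^\circ}$ is bounded by $D_Y$.* On an arc in $Y$ we have $P(x)=0$. Hence
$$Q(w)^q=P_e(x+w)-P(x)$$
has valuation at least $-(e-1)\nu-\nu/q$. So $v(Q(w))\ge-(e-\frac12)\nu/q$.

The other coefficients of $Q(w+T)$ have valuation at least $-(e-1)\nu/q$. Thus (7.1) applies with $\kappa=(m-j/2)\nu/q<\nu$. It gives
$$c_\phi(V)<1+2\nu\le3\nu .$$

*The cover $V$ is not bounded by $(1+\frac1{9e})D$.* Since $q>e+1$, there is $\lambda\in\mathbb F_q^n$ with $\lambda_1Q(\lambda)\ne0$. Take the arc $x=\lambda/t$, for which $\nu=1$. Above it there is a point with $w=\lambda\omega$, where
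$$\omega^q-\omega=1/t,\qquad z^p-z=f(\lambda)\,\omega^m .$$

The extension $K(\omega)/K$ has degree $q$ and a single break, equal to $1$. Its Herbrand function is $a\mapsto1+(a-1)/q$ for $a\ge1$. The extension $K(\omega,z)/K(\omega)$ has break $m$, since $p\nmid m$ and $f(\lambda)\neq0$. Therefore
$$c_\phi(V)\ge2+\frac{m-1}q>3+\frac1{3e}=\Big(1+\frac1{9e}\Big)\operatorname{ord}\phi^*D .$$

*Conclusion.* Suppose that $V'$ is bounded by $(1+\frac1{9e})D$ and that $V'|_{Y^\circ}\cong V|_{Y^\circ}$. Both $V$ and $V'$ are bounded by $4H$. Since $e\ge5$, Theorem A shows that $\pi_1(Y^\circ)\to\pi_1(\mathbb P^n,4H)$ is surjective. Hence $V'\cong V$, contradicting the previous step. ∎

The slopes of $V|_{Y^\circ}$ are less than $2\nu$ on every arc. So the same example, with modulus $2H$, shows that the exact isomorphism also fails if the modulus is used to bound the slopes instead of the conductors $c_\phi$.
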